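# Hyperbolic hypergeometric groups of degree at least eleven are thin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fuchs, Meiri and Sarnak conjectured that all but finitely many hyperbolic hypergeometric monodromy groups are thin. We prove this conjecture. Every such group of degree n ≥ 7 is thin, with the possible exception of nine explicit groups of degree 9. We also prove thinness of a group of degree 5 that the earlier methods cannot treat. The proofs use no machine computation.

## 1. Introduction

Let f, g ∈ ℤ[x] be coprime products of cyclotomic polynomials, both of degree n ≥ 3, with companion matrices A and B. By Levelt's theorem,

$$H=H(f,g)=\langle A,B\rangle\subset GL_n(\mathbb Z)$$

is the monodromy group of a hypergeometric equation ${}_nF_{n-1}$ (see [BH]). Following [FMS], H is *hyperbolic* if it preserves a rational quadratic form of signature (1, n−1). It is then *thin* if it has infinite index in the integral orthogonal group of that form. Thinness is unaffected by exchanging f and g or by the substitution x → −x. We call pairs related in this way *equivalent*.

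### Previous results

Fuchs, Meiri and Sarnak [FMS] showed that n must be odd and that the six groups with n = 3 are arithmetic. They described seven families with two or three parameters, and proved thinness for certain subfamilies and for many groups with n ≤ 9. For n = 5 there are 17 groups. Seven were shown to be thin in [FMS] and nine more by Bajpai and Nitsche [BN], leaving one open. To my knowledge the following has remained open.

**Conjecture** [FMS, Conjecture 2]. *All but finitely many hyperbolic hypergeometric groups are thin.*

### New results

**Theorem A.** *Let H(f,g) be hyperbolic of degree n ≥ 7. Then H(f,g) is thin, except possibly when n = 9 and (f,g) is equivalent to ((x−1)³F, (x+1)G) for one of the following nine pairs.*

| G | F |
|---|---|
| Φ₁₅ | Φ₉ |
| Φ₂₀ | Φ₇, Φ₉, Φ₃Φ₁₂ |
| Φ₂₄ | Φ₇, Φ₉ |
| Φ₃₀ | Φ₇, Φ₃Φ₅, Φ₃Φ₁₂ |

There are finitely many pairs in each degree, so Theorem A proves the conjecture.

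**Theorem B.** *The hyperbolic group H((x−1)³Φ₃, (x+1)Φ₁₂) of degree 5 is thin.*

Neither earlier method applies to this group (see the remark in §5). This identifies it as the case of degree 5 left open by [FMS] and [BN].

A footnote in [FMS] suggests that all groups with n ≥ 5 may be thin. I do not decide the nine groups in the table.

### Method

Our method has a parallel in Nagano's determination of the monodromy of four hypergeometric systems attached to K3 surfaces [Na]. He does not compute with generators. He reads the lattice off an elliptic fibration, using its reducible fibres and its Mordell–Weil group, and then compares the monodromy with the full orthogonal group.

Our argument resembles this comparison in reverse. A primitive isotropic vector ξ in an even lattice of signature (1, n−1) is the lattice version of an elliptic fibration. The Eichler transvections at ξ play the role of Mordell–Weil translations. Monodromy of finite index would contain a power of every such translation. This forces a root configuration A_{k−1}, that of a fibre of type I_k, in a large set of fibrations, and the discriminant group almost never allows this. Only the lattice is used, so the rank is unrestricted.

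Our tool is a signed count of walls, which is an intersection number with Millson's totally geodesic cycles [Mi]. The possibility of proving thinness through first cohomology is raised in the introduction of [FMS]. We do not use their classification into families.

## 2. The invariant lattice

Let H be hyperbolic and put V = ℚⁿ. The action of H on V is irreducible [BH, Proposition 3.3]. The isometry C = A⁻¹B has rank(C−1) = 1, so it is a reflection. Scale the form so that

$$Cx=x-(x,v)v,\qquad (v,v)=2 .$$

For the moment the signature is (1, n−1) or (n−1, 1). We call (x,x) the *norm* of x.

The subspace ℚ[A]v is H-invariant, so it equals V. The determinant formula for the rank-one perturbation B = AC of A gives

$$\frac{g(x)}{f(x)}=1+\big(v,(x-A)^{-1}Av\big)=1+\sum_{j\ge1}(v,A^jv)\,x^{-j}. \tag{1}$$

Hence all (v, Aʲv) are integers, and L = ℤ[A]v is an even H-invariant lattice. It is the ℤ-span of Hv, so also L = ℤ[B]v. The reflection C acts trivially on L^∨/L.

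Since det C = −1, we may exchange f and g so that f(0) = −1. Then x−1 divides f to an odd power, and g(1) ≠ 0. If n were even, x+1 would also divide f, and B would have no real eigenvalue. But every isometry of a Lorentzian space has an eigenvector in the closed light cone, by Brouwer's theorem. So n is odd, and

$$f=(x-1)f_1,\qquad g=(x+1)g_1$$

with f₁ and g₁ palindromic of even degree. Put

$$p=f_1(1),\qquad P=g_1(1),\qquad p'=g_1(-1),\qquad P'=f_1(-1).$$

Then p, p′ ≥ 0 and P, P′ > 0. A palindromic polynomial of degree 2m is xᵐφ(x+x⁻¹) with φ ∈ ℤ[y], and φ(2) ≡ φ(−2) mod 4. Therefore

$$P'\equiv\pm p,\qquad P\equiv \pm p'\pmod 4. \tag{2}$$

The substitution (A,B) → (−B,−A) preserves C and L and exchanges (p,P) with (p′,P′). We call it *the symmetry*.

**Lemma 1.** *There are vectors w, w′ ∈ L^∨, of orders 2P and 2P′ in L^∨/L, such that*

$$Aw=w,\qquad Bw'=-w',\qquad (A+1)w'=Av,$$

$$(w,v)=(w',v)=1,\quad (w,w')=\tfrac12,\quad t:=(w,w)=\frac{p}{2P},\quad t':=(w',w')=\frac{p'}{2P'} .$$

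*The signature is (1, n−1), and 0 ≤ t, t′ < ½.*

*Proof.* Put w = f₁(A)v/(2P). Then Aw = w. Multiplying (1) by f(x) and setting x = 1 gives (v, f₁(A)v) = g(1) = 2P. Thus (w, Aʲv) = 1 for all j. It follows that w ∈ L^∨ and (w,w) = f₁(1)/(2P). Since f₁ is monic of degree n−1, the vector f₁(A)v is primitive in L. So w has order 2P.

The symmetry gives w′. The equation ACw′ = −w′ reads (A+1)w′ = Av. Pairing this with w gives (w,w′) = ½.

The vectors v, w − v/2 and w′ − v/2 are mutually orthogonal, with norms 2, t − ½ and t′ − ½. They are nonzero, because v is an eigenvector of neither A nor B.

Suppose the signature were (n−1, 1). The only real eigenline of A is spanned by w, so Brouwer's theorem gives t ≤ 0. Likewise t′ ≤ 0. We would then have two orthogonal vectors of negative norm, which is impossible. So the signature is (1, n−1). The space v^⊥ is therefore negative definite, and t, t′ < ½. ∎

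Let 𝒞 be the component of {x ∈ V⊗ℝ : (x,x) > 0} containing v. Its rays form the hyperbolic space ℍⁿ⁻¹. Put

$$\sigma=-C,\qquad b=-B=A\sigma,\qquad \Gamma=\langle A,\sigma\rangle=\langle b,\sigma\rangle .$$

The elements A, σ and b fix w, v and w′ respectively, so Γ preserves 𝒞. Since ±Γ = ±H and L is commensurable with ℤⁿ, the group H is thin exactly when Γ has infinite index in O(L).

If Γ has finite index, it has finite covolume by the Borel–Harish-Chandra theorem, so its limit set is the whole sphere at infinity. This gives:

**(∗)** *If some Γ-orbit in ℍⁿ⁻¹ lies in a closed half-space, then H is thin.*

Finally put Λ = L + ℤw + ℤw′ ⊂ L^∨. Modulo L we have Aw ≡ w, Aw′ ≡ −w′ and σ ≡ −1, so Λ is Γ-invariant. By Lemma 1, the vector iw + jw′ + cv has norm

$$i^2t+j^2t'+ij+2c(i+j+c). \tag{3}$$

## 3. Counting walls

For μ ∈ Λ of negative norm, put

$$W(\mu)=\{\nu\in\mu+L:\ (\nu,\nu)=(\mu,\mu)\}.$$

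The *walls* ν^⊥, for ν ∈ W(μ), form a locally finite family in ℍⁿ⁻¹. So for x, y ∈ 𝒞 the sum

$$c_\mu(x,y)=\sum_{\nu\in W(\mu)}\big(\operatorname{sgn}(\nu,y)-\operatorname{sgn}(\nu,x)\big),\qquad \operatorname{sgn}0=0,$$

has finitely many nonzero terms. We have c_μ(x,z) = c_μ(x,y) + c_μ(y,z), and c_{γμ}(γx,γy) = c_μ(x,y) for γ ∈ Γ.

**Lemma 2.** *We have c_μ(v, γv) = 0 for every γ ∈ Γ and every μ ∈ Λ of negative norm.*

*Proof.* By the two identities above, the elements γ ∈ Γ for which this holds for all μ form a subgroup. It contains σ, because σv = v. It remains to treat A.

The rule Aʲv ↦ A¹⁻ʲv preserves all inner products in a spanning set. So it defines an isometry τ of L, with τA = A⁻¹τ. This isometry fixes w, because (w, Aʲv) = 1 for all j. It also fixes w′ = (A+1)⁻¹Av, because

$$\tau w'=(A^{-1}+1)^{-1}v=w'.$$

Hence τ preserves W(μ). It exchanges v and Av, so

$$c_\mu(v,Av)=c_\mu(Av,v)=-c_\mu(v,Av). \qquad ∎$$

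Let ξ ∈ L be primitive and isotropic, with (ξ,v) > 0. The space ξ^⊥/ℚξ is negative definite. So W(μ) ∩ ξ^⊥ consists of finitely many classes modulo ℤξ. Distinct classes have distinct images in ξ^⊥/ℚξ.

**Lemma 3.** *Suppose Γ has finite index in O(L). If ν₁, …, ν_m represent the classes of W(μ) ∩ ξ^⊥ modulo ℤξ, then ν₁ + ⋯ + ν_m ∈ ℚξ.*

*Proof.* Let u ∈ L ∩ ξ^⊥ with u ∉ ℚξ, so that (u,u) < 0. Consider the Eichler transvection

$$E_u x=x+(x,\xi)u-\big[(x,u)+\tfrac12(u,u)(x,\xi)\big]\xi .$$

It is an isometry of L that acts trivially on L^∨/L, and $E_u^j=E_{ju}$. After replacing u by a positive multiple, we may assume that E = E_u lies in Γ. By Lemma 2,

$$0=c_\mu(v,Ev)=\sum_{\nu\in W(\mu)}\big(\operatorname{sgn}(E^{-1}\nu,v)-\operatorname{sgn}(\nu,v)\big).$$

Group the terms with (ν,ξ) ≠ 0 into ⟨E⟩-orbits. For such ν, the function j ↦ (Eʲν, v) is a polynomial of degree exactly 2. It has the same sign as j → +∞ and as j → −∞. So the sum over each orbit telescopes to 0.

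The remaining vectors are ν_i + jξ with j ∈ ℤ. On these, E⁻¹ replaces j by j + (ν_i,u). The sign of (ν_i + jξ, v) passes from −1 to +1 as j increases. So these terms add up to 2(ν_i,u).

Thus Σν_i is orthogonal to every such u. These vectors span ξ^⊥, so Σν_i ∈ ℚξ. ∎

**Proposition 4.** *Suppose n ≥ 7 and Γ has finite index in O(L). Let μ ∈ Λ have norm −s, where 0 < s ≤ 1. Put k = 1/(1−s) if s < 1, and k = 2 if s = 1. Then k is an integer and kμ ∈ L.*

*Proof.* Let η ∈ L^∨. It suffices to show that k ∈ ℤ and (kμ,η) ∈ ℤ.

Add to η a large multiple of a vector of negative norm in L ∩ μ^⊥. This does not change (μ,η), and afterwards μ and η span a negative definite plane. Its orthogonal complement is indefinite of dimension n−2 ≥ 5. By Meyer's theorem, every indefinite rational form in at least five variables is isotropic. So there is a primitive isotropic ξ ∈ L orthogonal to both μ and η. We choose its sign so that (ξ,v) > 0.

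Apply Lemma 3 with ν₁ = μ, and give ξ^⊥/ℚξ the positive definite form −( , ). The images of ν₁, …, ν_m are distinct vectors of squared length s with sum zero. Their differences come from the even lattice L. So each difference has as squared length a positive even integer, which is at most 4s ≤ 4.

If some difference has squared length 4, then s = 1 and two of the images are opposite. Hence 2μ ∈ L + ℚξ.

Otherwise any two distinct images have inner product s−1. The squared length of their sum is then

$$0=m\big(s+(m-1)(s-1)\big),$$

so s = 1 − 1/m and k = m. Since every ν_i is congruent to μ modulo L, we get mμ ∈ L + ℚξ.

In both cases k ∈ ℤ and kμ ∈ L + ℚξ. As (ξ,η) = 0, it follows that (kμ,η) ∈ ℤ. ∎

## 4. Proof of Theorem A

Assume that n ≥ 7 and that Γ has finite index in O(L).

The vector w − w′ has norm −s, where s = 1 − t − t′ lies in (0,1]. Let k be the integer given by Proposition 4, so that kw ≡ kw′ mod L. Applying A gives kw ≡ −kw′. Hence 2kw and 2kw′ lie in L, and kw ∈ L if and only if kw′ ∈ L. By Lemma 1,

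$$P\mid k,\qquad P'\mid k,\qquad k/P\equiv k/P'\pmod 2. \tag{4}$$

If t = t′ = 0, then k = 2, while (2) gives 4 | P. This contradicts (4). So t + t′ = 1/k, that is,

$$p\cdot\frac kP+p'\cdot\frac k{P'}=2. \tag{5}$$

### 4.1. The case p, p′ > 0 does not occur

In this case (5) forces p = p′ = 1 and P = P′ = k. So t = t′ = 1/(2k). The integer k is odd by (2), and k ≥ 3 because t < ½.

**Suppose k ≥ 5.** Let z be the least positive integer with z² ≥ 2k−1. Then (z−1)² ≤ 2k−2, so

$$2k-1\le z^2\le 2k-1+2\sqrt{2k-2}\le 4k-5 .$$

By (3), the vector μ = zw + 2w′ − v has norm −s₁, where s₁ = 2 − (z²+4)/(2k). Thus 0 < s₁ ≤ 1 − 3/(2k). Proposition 4 gives a positive integer k₁ ≤ 2k/3 with k₁μ ∈ L.

Since μ − Aμ ≡ 4w′ mod L, we get 4k₁w′ ∈ L, so 2k | 4k₁. As k is odd, k | k₁. This is a contradiction.

**Suppose k = 3.** We first find a vector of norm −2 in L ∩ w^⊥.

Put y = 2w′ − v. Then (y,w) = 0, (y,y) = −4/3, and Aʲy ≡ (−1)ʲ2w′ mod L. Hence

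$$(A^iy,A^jy)\equiv(-1)^{i+j}\,\tfrac23\pmod{\mathbb Z}.$$

Give w^⊥ the positive definite form −( , ), and adjoin an orthogonal vector e with |e|² = 2/3. In the resulting Euclidean space, the vectors

$$r_j=A^jy+(-1)^je$$

have squared length 2 and integral inner products. They therefore generate a root lattice S. The sums r_j + r_{j+1} = Aʲ(A−1)v span w^⊥, so S has rank n.

The vector ω = 3e/2 satisfies ⟨ω,r_j⟩ = (−1)ʲ and |ω|² = 3/2. So ω ∈ S^∨. Moreover S ∩ ω^⊥ is generated by the sums r_j + r_{j+1}, so it lies in L ∩ w^⊥.

Let Δ be an irreducible component of rank d of the root system of S, and let ω_Δ be the projection of ω to its span. The Weyl group of Δ acts irreducibly on that span, so

$$\sum_{\alpha\in\Delta}\langle\omega,\alpha\rangle^2=\frac{2|\Delta|}{d}\,|\omega_\Delta|^2 .$$

If no root were orthogonal to ω, every term on the left would be at least 1. Summing |ω_Δ|² ≥ d/2 over the components would give |ω|² ≥ n/2 > 3/2. Hence there is δ ∈ L ∩ w^⊥ with (δ,δ) = −2.

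Now μ = 3w + δ has norm −½. Since 6w ∈ L, the set W(μ) is Γ-invariant. For ν, ν′ ∈ W(μ) we have (ν,ν′) ∈ ½ + ℤ, so ν and ν′ cannot span a negative definite plane. Distinct walls are therefore disjoint in ℍⁿ⁻¹. The incidence graph of the walls and the complementary chambers is a tree, on which Γ acts without inversions.

The elements A, σ and Aσ have finite order, since each preserves L and fixes a vector of positive norm. So each fixes a vertex of the tree. If two automorphisms of a tree and their product each fix a vertex, then the two have a common fixed vertex [Se, §I.6.5]. Hence Γ preserves a wall or a chamber, which contradicts (∗).

### 4.2. The case pp′ = 0

By the symmetry we may assume p = 0. Then 4 | P′ by (2), and p′ ∈ {1,2} by (5).

If p′ = 2, then k = P′ and P ≡ 2 mod 4. So k/P is even while k/P′ = 1, contradicting (4). Therefore p′ = 1 and k = 2P′. In particular t′ = 1/k and 8 | k. Also P is odd by (2).

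Let j be the largest odd integer with j² < k. By (3), the norm of iw + jw′ + ½(1−j)v is j²/k + i plus an integer independent of i. So for a suitable i ∈ ℤ this norm equals j²/k − 1. Proposition 4 then gives j² | k. Thus

$$8j^2\le k<(j+2)^2,$$

which forces j = 1 and k = 8. Since P is odd and divides k, we obtain

$$p=0,\qquad P=1,\qquad p'=1,\qquad P'=4. \tag{6}$$

The next lemma does not assume that Γ has finite index.

**Lemma 5.** *Suppose (6) holds and n ≥ 5. Put h = 8w′, and let R be L ∩ h^⊥ with the positive definite form ⟨ , ⟩ = −( , ). Then:*

1. *L = ℤh ⊕ R and (h,h) = 8;*
2. *1+b and 1−b are invertible on R;*
3. *v = h + (1+b)ρ for a root ρ ∈ R with ⟨ρ,bρ⟩ = 1;*
4. *R is D₄ or E₈.*

*Proof.* By Lemma 1, h ∈ L and (h,h) = 8. The characteristic polynomial of b on R is g₁(−x), and g₁(±1) = 1. This proves item 2.

The vector w − h/2 is orthogonal to h and has norm −2. We have bw = A(v−w) = bv − w. Hence

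$$(1+b)(w-h/2)=bv-h\in R .$$

By item 2, w − h/2 ∈ R. Put ρ = b⁻¹(w − h/2). Then v = h + (1+b)ρ, and (v,v) = 2 gives ⟨ρ,bρ⟩ = 1. This proves item 3.

Since L = ℤ[b]v ⊂ ℤh + ℤ[b]ρ, we get item 1 and R = ℤ[b]ρ. Consecutive roots bʲρ are not orthogonal, so R is an irreducible root lattice.

For an irreducible root lattice other than D₄, the square of every automorphism acts trivially on R^∨/R. But b²−1 is invertible on R^∨/R by item 2. So R is D₄ or unimodular, and in the latter case R = E₈. ∎

Since n ≥ 7, Lemma 5 gives n = 9. By (6), f = (x−1)³F and g = (x+1)G, where

$$\deg F=6,\quad F(-1)=1,\qquad \deg G=8,\quad G(\pm1)=1 .$$

The companion matrix B has finite order, so G is squarefree. Hence G is one of Φ₁₅, Φ₂₀, Φ₂₄, Φ₃₀.

Exchanging A and B in (1) and diagonalizing B gives

$$\frac{f(x)}{g(x)}=\frac12\sum_{g(\beta)=0}m_\beta\,\frac{x+\beta}{x-\beta},$$

where m_β is the Hermitian norm of the β-component of v. For the roots β of G, this component is nonzero and lies in h^⊥ ⊗ ℂ, so m_β < 0. On the unit circle the function √−1·f/g is therefore real, and its poles at the roots of G all have the same sign. So F has a root between any two consecutive roots of G on the upper half circle.

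In particular F has six distinct nonreal roots. Together with F(−1) = 1, this leaves F ∈ {Φ₇, Φ₉, Φ₃Φ₅, Φ₃Φ₁₂}. The arguments of the upper roots, divided by 2π, are as follows.

| G | arguments | F | arguments |
|---|---|---|---|
| Φ₁₅ | (1,2,4,7)/15 | Φ₇ | (1,2,3)/7 |
| Φ₂₀ | (1,3,7,9)/20 | Φ₉ | (1,2,4)/9 |
| Φ₂₄ | (1,5,7,11)/24 | Φ₃Φ₅ | (3,5,6)/15 |
| Φ₃₀ | (1,7,11,13)/30 | Φ₃Φ₁₂ | (1,4,5)/12 |

The interlacing pairs are exactly the nine listed in Theorem A. This completes the proof. ∎

## 5. Proof of Theorem B

The pair ((x−1)³Φ₃, (x+1)Φ₁₂) satisfies (6), so Lemma 5 applies with R = D₄. On R the isometry b has characteristic polynomial Φ₁₂. The form on V is

$$(\kappa h+y,\ \kappa'h+y')=8\kappa\kappa'-\langle y,y'\rangle .$$

We construct a Γ-invariant family of walls that misses the segment from h to v.

Put q = (1+b)ρ and r = (1−b)ρ. Then v = h + q, |q|² = 6, and r is a root. The operator

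$$T=(1-b)(1+b)^{-1}$$

is skew-adjoint and invertible on both R and R^∨. It satisfies Tq = r and T² = 1 − 4b(1+b)⁻².

On R^∨/R ≅ (ℤ/2)², the map b fixes no nonzero element. So b² + b + 1 = 0 there, that is, (1+b)² = b. It follows that

$$T^2y\equiv-3y \pmod{4R}\qquad\text{for all }y\in R^\vee. \tag{7}$$

Let U be the set of 24 unit vectors of R^∨. Define

$$\mathcal N=\{\nu=\kappa h+y:\ \kappa\in\tfrac12+\mathbb Z,\ \ y\in R^\vee,\ \ (\nu,\nu)=-1,\ \ Ty\in 3U+4R\}.$$

**Step 1: 𝒩 is Γ-invariant.** Invariance under −1 and b is clear, so we consider C. For ν = κh + y ∈ 𝒩, the number (ν,v) = 8κ − ⟨y,q⟩ is an integer. Since T²q ≡ q mod 4R,

$$\langle Ty,r\rangle=-\langle y,T^2q\rangle\equiv-\langle y,q\rangle\equiv(\nu,v)\pmod 4 .$$

The R^∨-component of Cν is y′ = y − (ν,v)q. Hence Ty′ ≡ Ty − ⟨Ty,r⟩r mod 4R. The reflection in the root r preserves 3U + 4R, so Cν ∈ 𝒩.

**Step 2: 𝒩 is not empty.** For u ∈ U, the vectors u and bu lie in different nonzero classes of R^∨/R, so ⟨u,bu⟩ = ±½. The sum of these numbers over U is 6 tr(b|R) = 0. So there is u ∈ U with ⟨u,bu⟩ = −½.

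For this u we have (1+b)u ∈ U and |(1−b)u|² = 3. By (7),

$$T(1-b)u=T^2(1+b)u\equiv-3(1+b)u \pmod{4R}.$$

Thus h/2 + (1−b)u ∈ 𝒩.

**Step 3: for ν ∈ 𝒩, the numbers (ν,h) and (ν,v) have the same sign.** Since 𝒩 = −𝒩, we may assume κ > 0. Suppose (ν,v) ≤ 0. As |y|² = 8κ² + 1, we get

$$8\kappa\le\langle y,q\rangle\le\sqrt{6(8\kappa^2+1)} .$$

This forces κ = ½, so |y|² = 3 and ⟨y,q⟩ ≥ 4.

By (7) and the definition of 𝒩, we have Ty ≡ T²u′ mod 4R for some u′ ∈ U. Write u′ = (1+b)u with u ∈ R^∨. Then y = (1−b)u + 4z for some z ∈ R. Expanding both sides shows that

$$4=|y|^2+|u'|^2=4\,|u+(1-b^{-1})z|^2+4\,|(1+b^{-1})z|^2 .$$

Nonzero vectors of R have squared length at least 2, and 1+b⁻¹ is injective. So z = 0 and |u| = 1. But then

$$\langle y,q\rangle=\langle u,(b-b^{-1})\rho\rangle\le 2\sqrt2<4,$$

a contradiction.

**Conclusion.** Fix ν ∈ 𝒩. By Steps 1 and 3, for every γ ∈ Γ we have

$$\operatorname{sgn}(\nu,\gamma h)=\operatorname{sgn}(\nu,\gamma v).$$

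Since bh = h and σv = v, this common sign is unchanged when γ is replaced by γb or by γσ. It is therefore constant on Γ. So the orbit Γh lies on one side of the wall ν^⊥, and H is thin by (∗). ∎

**Remark** (not used in the proofs). The criterion of [FMS] needs the reflections in vectors of norm −2 to generate a subgroup of infinite index in O(L). For L = ⟨8⟩ ⊕ D₄(−1) that index is finite [Ni].

A ping-pong argument as in [BN] would show that Γ = ⟨b⟩ ∗ ⟨σ⟩, which is false here. In suitable coordinates on ∂ℍ⁴ = ℝ³ ∪ {∞},

$$A(x_1,x_2,x_3)=(x_3+1,\,x_1,\,x_2),\qquad \sigma(x)=-x/|x|^2 .$$

The element bσbσb = A³σ is then x ↦ (1,1,1) − x/|x|². It has order 6, whereas it would have infinite order in the free product.
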